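\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Large Deviations and Max--Min Vector Equilibrium Problems\\ for Multiple Orthogonal Polynomial Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

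\begin{document}
\maketitle

\begin{abstract}
We consider multiple orthogonal polynomial ensembles with any number of polynomial exponential weights, and the Hermitian two-matrix model with a second potential of arbitrary degree. We prove a large deviation principle whose rate function is the supremum, over systems of contours, of the minimal energy in a constrained vector equilibrium problem of Nikishin type. The limiting spectral distribution is then characterized by a max--min problem. No symmetry, convexity or regularity of the limit is assumed. The results cover the external source model and the non-centered Wishart matrix when the perturbation has finitely many distinct eigenvalues, respectively singular values. The proof rests on an exact expression of a Pick determinant as the energy of a matrix valued function.
\end{abstract}

\section{Introduction and statement of the results}

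\subsection{Introduction}

Since the work of Ben Arous and Guionnet \cite{BAG}, it is known that the large deviations of the spectral measure in a unitary invariant matrix model are governed by the logarithmic energy
\[
I(\mu)=I(\mu,\mu),\qquad I(\mu,\nu)=\iint\log\frac1{|x-y|}\,d\mu(x)d\nu(y).
\]
If an external source or a second matrix breaks the invariance, the eigenvalues form a multiple orthogonal polynomial (MOP) ensemble \cite{BK,KM,Ku}. Its large $N$ limit has been described in two ways.

The first is dynamical. Following Cabanal-Duvillard and Guionnet \cite{CDG}, large deviation principles (LDPs) were obtained for an external source by Guionnet and Zeitouni \cite{GZ}, for the two-matrix model by Guionnet \cite{Gu}, and for rectangular matrices by Guionnet and Huang \cite{GH}. Their rate functions are infima over paths of measures.

The second uses a vector equilibrium problem, and it has been available only in special cases. Such problems were found for the two-matrix model with an even quartic second potential \cite{DK,DKM}, and for a symmetric source with two eigenvalues and an even potential \cite{BDK}. There the symmetry places the auxiliary measures on the coordinate axes. Aptekarev, Lysov and Tulyakov \cite{ALT} suggested that the general case requires unknown contours in the plane. For a source with two eigenvalues, Mart\'inez-Finkelshtein and Silva \cite{MFS} showed, under a boundedness assumption, that limiting distributions come from critical points of a vector energy. In the scalar theory the right contours are selected by maximizing the equilibrium energy \cite{GR,Ra,KS}. The vector version of this principle is discussed in \cite[Section 6.7]{Ra}.

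Hardy and Kuijlaars \cite{HK} asked whether vector energies are large deviation rate functions. They proved that this is so for a non-centered Wishart matrix whose mean has a single singular value. They left open the external source and two-matrix models, and the relation with the rate function of \cite{CDG}; the same questions are raised in \cite{DKM}. Their proof, like those for Angelesco and Nikishin ensembles \cite{ESS,BLW}, starts from a Coulomb gas with a positive density. No such gas is known for general weights.

In this paper we answer these questions, in max--min form, for any number of weights and without symmetry.

\subsection{The ensembles}

Let $r\ge2$ and $N=n_1+\dots+n_r$, with $n_j/N\to m_j>0$. Given entire weights $w_1,\dots,w_r$ depending on $N$, set
\[
D_N(x)=\det\big[x_i^{\,l}\,w_j(x_i)\big],\qquad \Delta(x)=\prod_{i<k}(x_k-x_i).
\]
The rows are indexed by $1\le i\le N$ and the columns by $S_0=\{(j,l):0\le l<n_j\}$. We study $\mu^N=\frac1N\sum_i\delta_{x_i}$ under the probability measure on $\R^N$
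\begin{equation}\label{ens}
d\PP_N=\frac1{Z_N}\,|\Delta(x)D_N(x)|\prod_{i=1}^Ne^{-NV(x_i)}dx_i,
\end{equation}
for two classes of weights.

\begin{itemize}
\item[(E)] $w_j=e^{NQ_j}$, where the $Q_j$ are real polynomials with non-constant pairwise differences. We put $d=\max_j\deg Q_j$.
\item[(T)] $w_j(x)=\int_\R y^{j-1}e^{N(xy-W(y))}dy$, where $W$ is a real polynomial of even degree $r+1$ with positive leading coefficient, and $n_j=\#\{l\ge0:rl+j\le N\}$. We put $d=1+1/r$.
\end{itemize}
The potential $V$ is continuous, and $C^{-1}|x|^q-C\le V(x)\le C(1+|x|^q)$ for some $q>d$.

For $Q_j(x)=a_jx$, \eqref{ens} is the eigenvalue distribution of the external source model $e^{-N\Tr(V(M)-AM)}dM$, where $A$ has the eigenvalue $a_j$ with multiplicity $n_j$ \cite{BK}. In class (T) it is the eigenvalue distribution of $M_1$ in the two-matrix model $e^{-N\Tr(V(M_1)+W(M_2)-M_1M_2)}dM_1dM_2$ \cite{KM}. A non-zero coupling constant can be absorbed in $W$.

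\subsection{The vector equilibrium problem}

\paragraph{Fields and constraints.}
Let $\theta_1(z)\ge\dots\ge\theta_r(z)$ be the decreasing rearrangement of the numbers
\[
\re f_j(z)+m_j\log^+|z|,\qquad z\in\C.
\]
Here $f_j=Q_j$ in class (E), and the $f_j(z)$ are the critical values of $y\mapsto zy-W(y)$ in class (T). The map $\theta$ is locally Lipschitz and its partial sums are subharmonic. Hence
\[
\sigma_p=\frac1{2\pi}\nabla^2(\theta_1+\dots+\theta_p)
\]
is a positive measure. The last one, $\sigma_r$, is the uniform probability measure on the unit circle.

\paragraph{Contours.}
We attach to the weights an $r$-dimensional space $E$, a linear form $\ell$ on $E$ and, for large $|z|$, subspaces $F_p^\infty(z)$ of dimension $p$.
\begin{itemize}
\item[(E)] $E=\C^r$ and $\ell$ is the sum of the coordinates. The space $F_p^\infty(z)$ is spanned by the basis vectors corresponding to $\theta_1(z),\dots,\theta_p(z)$.
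\item[(T)] $E$ is the dual of the homology space of paths joining the $r+1$ sectors where $e^{-W}$ decays, and $\ell$ is evaluation on the path $\R$. The space $F_p^\infty(z)$ is the annihilator of the steepest descent paths of $zy-W(y)$ corresponding to $\theta_{p+1}(z),\dots,\theta_r(z)$.
\end{itemize}
In both cases $F_p^\infty$ is locally constant where $\theta_p>\theta_{p+1}$. In class (T) this holds because a steepest descent path can only jump by paths through lower saddle points.

A \emph{flag field} is a map $z\mapsto F(z)=(F_1(z)\subset\dots\subset F_r(z)=E)$, with $\dim F_p=p$, which is defined and locally constant off a locally finite union of analytic arcs, takes finitely many values on bounded sets, and equals $F^\infty$ near infinity. It enters the problem only through the closed sets
\[
\Gamma_p=\{z: F_p\text{ is not constant near }z\},\qquad
\Omega_p=\overline{\{z:\ell|_{F_p(z)}\ne0\}}.
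\]
The sets $\Gamma_1,\dots,\Gamma_{r-1}$ are our contours. Note that $\Omega_r=\C$.

\paragraph{Measures and energy.}
Let $\mu\in\cM_1(\R)$ be a probability measure with $\int Vd\mu<\infty$. A vector $\nu=(\nu_1,\dots,\nu_{r-1})$ of locally finite signed measures is \emph{admissible} for $(\mu,F)$ if there is a decomposition $\mu=\mu_1+\dots+\mu_r$, with $\mu_p\ge0$ carried by $\Omega_p$, such that
\begin{equation}\label{constr}
\nu_p\le\sigma_p+\mu_{p+1}+\dots+\mu_r,\qquad\text{with equality off }\Gamma_p .
\end{equation}
With $\nu_0=\mu$ and $\nu_r=\sigma_r$, its energy is
\begin{equation}\label{J}
\cJ(\mu,\nu)=\frac12I(\mu)+\frac12\sum_{p=1}^r\|\nu_{p-1}-\nu_p\|^2+\int(V-\theta_1)d\mu+\sum_{p=1}^{r-1}\int(\theta_p-\theta_{p+1})\,d(\nu_p-\sigma_p).
\end{equation}
The last integrals are finite, since $\theta_p=\theta_{p+1}$ on $\Gamma_p$ near infinity. We use the definition
\begin{equation}\label{norm}
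\|\omega\|^2=\sup_\varphi\Big\{2\int\varphi\,d\omega-\frac1{2\pi}\int_\C|\nabla\varphi|^2\Big\},
\end{equation}
where $\varphi$ runs over compactly supported Lipschitz functions. This equals $I(\omega)$ when $\omega$ is the difference of two measures of equal mass with finite energy and finite logarithmic moment. For such measures the quadratic part of \eqref{J} is the Nikishin energy
\[
\sum_{p=0}^{r-1}I(\nu_p)-\sum_{p=0}^{r-1}I(\nu_p,\nu_{p+1}).
\]

As an example, take $r=2$, $Q_j=\pm az$, $m_j=1/2$, $F=F^\infty$ and $\mu_1=\mu$. Then $\nu_1-\sigma_2/2$ lives on $i\R$, has mass $1/2$, and is bounded above by $\frac a\pi|dz|$. One recognizes the functional and the constraint of \cite{BDK} and, in the variable $z^2$, those of \cite{HK}.

\subsection{Statement of the results}

We set
\[
\cI_F(\mu)=\min_{\nu\text{ admissible}}\cJ(\mu,\nu),\qquad \cI(\mu)=\sup_F\,\cI_F(\mu),
\]
with the value $+\infty$ when $\int Vd\mu=\infty$. We give $\cM_1(\R)$ its weak topology.

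\begin{theorem}\label{main}
In both classes, $(\mu^N)_N$ satisfies an LDP in the scale $N^2$ with good rate function $\cI-\min\cI$. More precisely:
\begin{itemize}
\item[\rm(a)] $\cI$ has compact level sets, is strictly convex where it is finite, and has a unique minimizer $\mu^*$.
\item[\rm(b)] $\lim N^{-2}\log Z_N=-\cI(\mu^*)$.
\item[\rm(c)] For closed $\mathcal F$, $\ \limsup N^{-2}\log\PP_N(\mu^N\in\mathcal F)\le\cI(\mu^*)-\inf_{\mathcal F}\cI$.
\item[\rm(d)] For open $\mathcal O$, $\ \liminf N^{-2}\log\PP_N(\mu^N\in\mathcal O)\ge\cI(\mu^*)-\inf_{\mathcal O}\cI$.
\end{itemize}
\end{theorem}

In particular $\mu^N\to\mu^*$ almost surely. The second theorem characterizes $\mu^*$ by vector equilibrium problems on fixed contours.

\begin{theorem}\label{maxmin}
For every flag field $F$, the minimum $\mathcal E(F)$ of $\cJ(\mu,\nu)$ over all $\mu$ and all admissible $\nu$ is attained, and the first component $\mu_F$ of a minimizer is unique. Moreover
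\[
\sup_F\mathcal E(F)=\cI(\mu^*),\qquad \|\mu_F-\mu^*\|^2\le2\Big(\sup_{F'}\mathcal E(F')-\mathcal E(F)\Big).
\]
Thus $\mu_F\to\mu^*$ along every maximizing sequence of flag fields.
\end{theorem}

\subsection{Consequences and variations}

\subsubsection{The dynamical rate functions}
Rate functions are unique. Hence, for the external source and two-matrix models above, the rate functions that result from \cite{CDG,GZ,Gu} equal $\cI-\min\cI$. For these two models the new content is this identification, together with Theorem \ref{maxmin}. For general polynomials $Q_j$, the LDP itself appears to be new.

\subsubsection{Non-centered Wishart matrices}
Fix an integer $\alpha\ge0$. Let $X$ be a complex $(N+\alpha)\times N$ matrix with density proportional to $e^{-N\Tr(X-A)^*(X-A)}$. Suppose that the singular values of $A$ take the distinct values $a_1,\dots,a_k>0$, with limiting proportions $c_1,\dots,c_k>0$. For $\mu\in\cM_1(\R_+)$, let $\hat\mu$ be the symmetric measure whose image under $s\mapsto s^2$ is $\mu$.

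\begin{corollary}\label{wishart}
Let $\cI$ be the functional of class {\rm(E)} for the $2k$ polynomials $\pm a_jz$, the masses $c_j/2$ and $V(s)=s^2/2$. The spectral measure of $X^*X$ satisfies an LDP in the scale $N^2$ whose rate function is $2\cI(\hat\mu)$, up to an additive constant.
\end{corollary}

The model of \cite{HK} is the case $k=1$.

\subsection{Open problems}

We do not prove that the supremum over $F$ is attained. For polynomial $V$ we expect a maximizer whose contours have the S-property, which would be a starting point for a Riemann--Hilbert analysis. It would also be interesting to treat weights with singularities in the finite plane.

\subsection{Strategy of the proof}

The determinant $D_N$ is subject to cancellations, so we first replace $|D_N|^2$ by a sum of squared minors. This sum is a Pick determinant on a large disc. In Section \ref{s2} we express its logarithm exactly through an energy of positive matrix valued functions. In the scale $N^2$ such a function degenerates into a flag field together with $r$ ordered weights, which we call a profile. In Section \ref{s3} we show that minimizing over profiles is the convex dual of the vector equilibrium problem. In Section \ref{s4} we prove matching bounds for the Pick determinant, and we return to $D_N$ by changing a small proportion of its rows and columns.

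Several ideas are borrowed. The energy is a form of the Donaldson, or Wess--Zumino--Witten, functional \cite{Do}, written in triangular coordinates as in \cite{GK}. Lemma \ref{PW} is a version of the Polyakov--Wiegmann identity \cite{PW}. A profile is a map into a Euclidean building, and such maps were obtained as limits of linear differential equations in \cite{KNPS}; no theory of buildings is needed here. The ordering of the weights goes back to Nuttall \cite{Nu}. For line bundles, the relation between Gram determinants and energy is the subject of \cite{BB}.

Throughout, $N$ is large and $C$ is a constant independent of $N$. Integrals without a differential are taken with respect to area.

\section{Pick determinants as energies}\label{s2}

Identify $E$ with $\C^r$ so that $\ell$ is the first coordinate. We write $\D_R=\{|z|<R\}$ and $[f]=\diag(f,1,\dots,1)$. For a matrix $\Xi$, let $e(\Xi)$ be the sum of the squared moduli of its eigenvalues.

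We will use a standard consequence of the Riesz representation and Harnack's inequality. If $K$ is a compact set and $J$ a segment, both inside an open disc, there is $C>0$ such that
\begin{equation}\label{harnack}
\int_Ju\,|dz|\ge C\max_Ku\qquad\text{for all subharmonic $u\le0$ on the disc.}
\end{equation}

\subsection{The weights}

\begin{lemma}\label{weights}
There are entire invertible matrices $Y_N$ with first row $(w_1,\dots,w_r)$ such that the following hold.
\begin{itemize}
\item[\rm(a)] $Y_N'=NY_N\Xi$ for a polynomial matrix $\Xi$ independent of $N$, and for $R\ge1$
\[
\frac1{4\pi}\int_{\D_R}\big(|\nabla\theta|^2-e(\Xi)\big)=\frac12\sum_jm_j^2\log R.
\]
\item[\rm(b)] $\|Y_N(z)\|\le e^{CN(1+|z|^d)}$.
\item[\rm(c)] Fix a large $R$ and let $\hat Y=Y_N\diag(R^{n_j-1/2})$. Uniformly on $|z|=R$, the matrix $\hat Y\hat Y^*$ lies between $e^{-o(N)}$ and $e^{o(N)}$ times $\sum_pe^{2N\theta_p}\Pi_p$. Here $\Pi_p$ is the orthogonal projection on $F_p^\infty$, and any adjacent value of $F^\infty$ may be used at a jump.
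\item[\rm(d)] If $f=\sum_{S_0}c_{j,l}z^lw_j$, then $\int_0^1\log|f(x)|\,dx\ge\log\max|c_{j,l}|-CN$.
\end{itemize}
\end{lemma}

\begin{proof}
In class (E) take $Y_N=\diag(e^{NQ_j})$ in the original basis, so that $\Xi=\diag(Q_j')$. In class (T) let the $j$-th column of $Y_N$ be the linear form $\gamma\mapsto\int_\gamma y^{j-1}e^{N(zy-W(y))}dy$. Then $\Xi$ is the companion matrix of $W'(y)-z$. In both cases the eigenvalues of $\Xi$ are the $f_j'$, and $\sum m_jf_j'$ is a polynomial. The cross term in $\sum|f_j'+m_j/z|^2$ therefore has mean zero on circles, which gives (a). Part (b) is immediate.

Part (c) is clear in class (E). In class (T), let $y_j$ be the saddle points. At all but finitely many points of the circle, the saddle point method gives
\[
Y_N=N^{-1/2}\diag(e^{Nf_j})\big(c_jy_j^{k-1}+o(1)\big)_{j,k},\qquad c_j\neq0,
\]
in the basis dual to the steepest descent paths. This proves (c) at these points, and it shows that $Y_N$ is invertible. Both matrices in (c) change by a factor at most $Ce^{CN|z-z'|}$ from $z$ to $z'$. The estimate is therefore uniform.

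For (d), normalize $\max|c_{j,l}|=1$. By (b) and \eqref{harnack}, it suffices to find $\rho$ independent of $N$ and $f$ with $\max_{|z|\le\rho}|f|\ge e^{-CN}$.

In class (E), write $f=\sum p_je^{NQ_j}$, omit the zero terms, and let $M_j=\max_{|z|=\rho}|p_j|$. The mean of $\log(M_j/|p_j|)$ on the circle is at most $N\log2$. So all the inequalities $|p_j|\ge M_je^{-4rN}$ hold on three quarters of the circle. If $\rho$ is large then, whatever the $M_j$, the numbers $N^{-1}\log M_j+\re Q_j$ differ pairwise by more than $4r+1$ on half of the circle. At a point of both sets, one term of $f$ exceeds each of the others by a factor $e^N$. This gives the bound.

In class (T), write $\mathcal Lg(z)=\int_\R g(y)e^{N(zy-W(y))}dy$. Integration by parts gives
\[
z\,\mathcal Ly^k=\mathcal L\big(W'y^k-\tfrac kNy^{k-1}\big).
\]
By induction on $k<N$, $\mathcal Ly^k$ is a combination of the $z^lw_j$ with $rl+j-1\le k$. The top coefficient is non-zero, and the moduli of the coefficients sum to at most $C^{k+1}$. Hence $f=\mathcal Lg$ for a polynomial $g$ of degree less than $N$ whose largest coefficient has modulus $\|g\|\ge e^{-CN}$. Shifting the path by $\pm i$ gives $|f(it)|\le\|g\|e^{CN-N|t|}$ for real $t$. Also $\max_{[-1,1]}|ge^{-NW}|\ge e^{-CN}\|g\|$. In the Fourier inversion formula for $ge^{-NW}$, the range $|t|>\rho$ is thus negligible when $\rho$ is large, and the bound follows.
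\end{proof}

\subsection{An energy for positive matrices}

Let $H$ be a Lipschitz map from $\overline{\D}_R$ to the positive definite matrices. Write $H=GG^*$, with $G$ lower triangular with diagonal entries $e^{\varphi_j}$. Thus $e^{2\varphi_1}=H_{11}$. Put
\[
\alpha=G^{-1}\bar\partial G,\qquad X=G^{-1}(\partial H)H^{-1}G=G^{-1}\partial G+\alpha^*,
\]
and define
\begin{equation}\label{S}
\cS(H)=\frac1{4\pi}\int_{\D_R}\Big(\sum_j|\nabla\varphi_j|^2+2\sum_{k<j}|\alpha_{jk}|^2\Big)
=\frac1{4\pi}\int_{\D_R}\Big(\sum_j|X_{jj}|^2+2\sum_{k<j}|X_{kj}|^2\Big).
\end{equation}
This is non-negative and conformally invariant. The integrand does not change under $H\mapsto LHL^*$ with $L$ constant and lower triangular. If $f$ is holomorphic and non-zero, then $H\mapsto[f]H[f]^*$ adds $\log|f|$ to $\varphi_1$ and changes nothing else in the integrand.

\begin{lemma}\label{PW}
Let $Z$ be holomorphic and invertible near $\overline\D_R$. If $H=1$ on the boundary, then $\cS(ZHZ^*)=\cS(ZZ^*)+\cS(H)$. In particular, $ZZ^*$ minimizes $\cS$ among maps with the same boundary values.
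\end{lemma}

\begin{proof}
We compute the first variation at a smooth $H$. Let $\delta G=G\xi$, where $\xi$ is compactly supported and lower triangular with real diagonal. Then $\delta\alpha=\bar\partial\xi+[\alpha,\xi]$. Since $2\pi\cS=\int(|\alpha|^2+|\diag\alpha|^2)$ in the Hilbert--Schmidt norm, integration by parts gives
\[
\delta\cS=-\frac1\pi\int\re\Tr(\xi\mathcal K),\qquad \mathcal K=\partial\alpha+\bar\partial\alpha^*+[\alpha,\alpha^*].
\]
The matrix $\mathcal K$ is Hermitian and equals $\bar\partial X+[\alpha,X]=G^{-1}\bar\partial(\partial H\,H^{-1})G$. Hence
\[
\delta\cS=-\frac1{2\pi}\int\Tr\big(\delta H\,H^{-1}\,\bar\partial(\partial H\,H^{-1})\big),
\]
and this expression is invariant under $H\mapsto ZHZ^*$. Integrating it along the segment from $1$ to $H$ proves the lemma when $H-1$ is smooth with compact support. The general case follows by approximation.
\end{proof}

\subsection{An exact formula}

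Let $Y$ be holomorphic and invertible near $\overline\D_R$. For $x\in\D_R^n$ set
\[
P_Y(x)=\det\left[\frac{\ell Y(x_i)\,(\ell Y(x_k))^*}{1-x_i\bar x_k/R^2}\right],\qquad
P_0(x)=\det\left[\frac1{1-x_i\bar x_k/R^2}\right].
\]
Let $b_x(z)=R(z-x)/(R^2-\bar xz)$ and $B=\prod_ib_{x_i}$. Cauchy's formula reads
\begin{equation}\label{cauchy}
P_0(x)=\frac{R^n|\Delta(x)|^2}{\prod_{i,k}(R-x_i\bar x_k/R)}=\frac{\prod_{i\ne k}|b_{x_k}(x_i)|}{\prod_i(1-|x_i|^2/R^2)}.
\end{equation}
The quotients $P_Y/P_0$ and $P_Y/|\Delta|^2$ extend continuously to coinciding points.

We now run the Schur--Potapov algorithm. Choose a constant unitary matrix $U_1$ such that $\ell Y(x_1)U_1$ has only its first entry non-zero. Then
\[
Y^{(1)}=[b_{x_1}]^{-1}\,YU_1\,[b_{x_1}]
\]
is again holomorphic and invertible. Repeating this at $x_2,\dots,x_n$, we arrive at the holomorphic invertible matrix
\[
\Phi=[B]^{-1}Y\Theta,\qquad\Theta=U_1[b_{x_1}]\cdots U_n[b_{x_n}].
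\]
The matrix $\Theta$ is contractive in the disc and unitary on its boundary. Let $h$ be the harmonic function with boundary values $\log|\ell Y|=\log|\ell\Phi|$.

\begin{proposition}\label{exact}
We have
\[
\frac12\log\frac{P_Y}{P_0}(x)=\cS(\Phi\Phi^*)-\cS(YY^*)+\sum_{i=1}^nh(x_i).
\]
\end{proposition}

\begin{proof}
Taking Schur complements in both determinants gives
\[
\frac{P_Y}{P_0}(x_1,\dots,x_n)=|\ell Y(x_1)|^2\,\frac{P_{Y^{(1)}}}{P_0}(x_2,\dots,x_n).
\]
It is thus enough to treat $n=1$. By conformal invariance we take $R=1$ and $x_1=0$. Put $Z=YU_1$ and $\psi=\log|\ell\Phi|$. Lemma \ref{PW}, applied to $H_\eps=[\max(|z|,\eps)^2]$, gives
\begin{equation}\label{e1}
\cS(ZH_\eps Z^*)=\cS(YY^*)+\tfrac12\log(1/\eps).
\end{equation}
We compute the left-hand side in a second way as $\eps\to0$.

On $|z|>\eps$ we have $ZH_\eps Z^*=[z]\Phi\Phi^*[z]^*$. This region contributes
\begin{equation}\label{e2}
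\cS(\Phi\Phi^*)+h(0)-\psi(0)+\tfrac12\log(1/\eps)+o(1).
\end{equation}
On $|z|<\eps$ put $z=\eps\zeta$, and write $Z$ in blocks of sizes $1$ and $r-1$. Since $Z_{12}(0)=0$,
\[
[\eps]^{-1}Z(\eps\zeta)[\eps]\longrightarrow\begin{pmatrix}Z_{11}(0)&\zeta Z_{12}'(0)\\0&Z_{22}(0)\end{pmatrix}.
\]
Up to a constant lower triangular factor on the left and a constant unitary factor on the right, the limit is $T=1+\zeta e_1c$. Here $c$ is a row vector with $c_1=0$ and $|c|=|Z_{12}'(0)|/|Z_{11}(0)|$. The small disc therefore contributes $\cS(TT^*)+o(1)$.

For $H=TT^*$ we have $\partial H\,H^{-1}=e_1c$. So $X_{kj}=a_ka'_j$, with $a=G^{-1}e_1$ and $a'=cG$. Let $s=|\zeta|^2$ and $t_j=\sum_{k>j}|c_k|^2$. For $j\ge1$,
\[
p_j:=\sum_{k\le j}|a_k|^2=\frac1{1+st_j},\qquad q_j:=\sum_{k>j}|a'_k|^2=\frac{t_j}{1+st_j}.
\]
Indeed, $1/p_j$ is the squared distance from the first row of $T$ to the span of rows $2,\dots,j$. Likewise $q_j$ is the squared distance from $c=cT$ to the span of the first $j$ rows. Thus $p_j=1-sq_j$ for $j\ge1$, while $(p_0,q_0)=(0,t_1)$. The bracket in \eqref{S} equals
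\[
\sum_{j=1}^r(q_{j-1}-q_j)(p_{j-1}+p_j)=(t_1-q_1)p_1+q_1(1+p_1)=\frac{2t_1}{1+st_1}.
\]
Hence $\cS(TT^*)=\frac12\log(1+|c|^2)=\psi(0)-\log|\ell Y(0)|$. Adding this to \eqref{e2} and comparing with \eqref{e1} ends the proof.
\end{proof}

\begin{corollary}\label{test}
Let $H$ be Lipschitz and equal to $YY^*$ on the boundary. Let $0<\eps<1$, and let $\omega_i$ be the harmonic measure of the circle $|b_{x_i}|=\eps$ seen from $x_i$. Then
\[
\frac12\log P_Y(x)\le\cS(H)-\cS(YY^*)+\sum_i\int\varphi_1\,d\omega_i-\frac12\sum_i\log\big(\eps(1-|x_i|^2/R^2)\big).
\]
\end{corollary}

\begin{proof}
We may assume that the $x_i$ are distinct. Let $\beta=\sum_i\log\max(|b_{x_i}|,\eps)$ and $\tilde G=[B]^{-1}G[Be^{-\beta}]$. This matrix is Lipschitz and lower triangular, and $\tilde G\tilde G^*=\Phi\Phi^*$ on the boundary. Passing from $G$ to $\tilde G$ replaces $\varphi_1$ by $\varphi_1-\beta$ and multiplies $|\alpha_{j1}|$, for $j>1$, by $|B|e^{-\beta}\le1$. Lemma \ref{PW} and Green's formula give
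\[
\cS(\Phi\Phi^*)\le\cS(\tilde G\tilde G^*)\le\cS(H)+\sum_i\Big(\int\varphi_1\,d\omega_i-h(x_i)-\frac12\int\beta\,d\omega_i\Big).
\]
By subharmonicity, $\int\beta\,d\omega_i\ge\log\eps+\sum_{k\ne i}\log|b_{x_k}(x_i)|$. Now use Proposition \ref{exact} and \eqref{cauchy}.
\end{proof}

The link with $D_N$ is the Cauchy--Binet formula. For a set $S$ of $n$ pairs $(j,l)$ with $l\ge0$, let $D_S(x)$ be the determinant with columns $x_i^lw_j(x_i)$, $(j,l)\in S$. Let $t(S)$ be the sum of $|l-n_j+\frac12|$ over the symmetric difference of $S$ and $S_0$. Writing $P=P_{\hat Y}$ from now on, we have
\begin{equation}\label{CB}
P(x)=R^{\,\sum n_j^2}\sum_{|S|=n}R^{-2t(S)}|D_S(x)|^2.
\end{equation}

\subsection{The large $N$ limit}

\begin{lemma}\label{wkb}
Let $\Psi_N$ be holomorphic and invertible on an open set, with $N^{-1}\Psi_N^{-1}\Psi_N'\to\Xi_0$ locally uniformly. Let $H=\Psi_N\Psi_N^*$.
\begin{itemize}
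\item[\rm(a)] In $L^1_{\rm loc}$, $\ N^{-2}\sum_j|\nabla\varphi_j|^2\to e(\Xi_0)$ and $N^{-2}\sum_{k<j}|\alpha_{jk}|^2\to0$.
\item[\rm(b)] Suppose that the singular values $s_1\ge\dots\ge s_r$ of $\Psi_N$ satisfy $N^{-1}\log s_p\to\lambda_p$. Then $\lambda$ is locally Lipschitz and $|\nabla\lambda|^2\le e(\Xi_0)$ almost everywhere. Along a subsequence, the span of the top $p$ eigenvectors of $H$ converges on $\{\lambda_p>\lambda_{p+1}\}$ to a locally constant subspace.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The matrix $X$ is unitarily conjugate to $\Psi_N^{-1}\Psi_N'$, so $X=O(N)$ and $\nabla\varphi_j=O(N)$. Here $\mathcal K=0$. Summing its first $p$ diagonal entries gives
\[
2\partial\bar\partial(\varphi_1+\dots+\varphi_p)=\sum_{k\le p<j}|\alpha_{jk}|^2.
\]
The right-hand side is therefore $O(N)$ in $L^1_{\rm loc}$. So the strictly upper triangular part of $X/N$ tends to $0$ in measure, and its diagonal entries tend, as a multiset, to the eigenvalues of $\Xi_0$.

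(b) Write $\Psi_N(z+t)=\Psi_N(z)T$, and let $\xi_j$ be the eigenvalues of $\Xi_0(z)$. Apply Gronwall's lemma in a norm adapted to $\Xi_0(z)$. It shows that $\limsup N^{-1}\log\|\wedge^pT\|$ is at most the sum of the $p$ largest numbers $\re(t\xi_j)$, plus $o(|t|)$. For $p=r$ the limit exists and equality holds. By the Gelfand--Naimark theorem \cite[Theorem III.4.5]{Bh}, the vector $\log s(\Psi_NT)-\log s(\Psi_N)$ is majorized by $\log s(T)$. Hence $\lambda$ is locally Lipschitz, and its derivative in the direction $t$ is majorized by $(\re t\xi_j)_j$. Adding the squared norms for $t=1$ and $t=i$ gives the gradient bound.

In an eigenbasis of $H$, the entry $(j,k)$ of $\nabla H$ is $O(Ns_js_k)$. Where $\lambda_p>\lambda_{p+1}$, first order perturbation theory bounds the gradient of the spectral projection by $CNs_{p+1}/s_p$. This is exponentially small.
\end{proof}

The matrix $N^{-1}\hat Y^{-1}\hat Y'$ is conjugate to $\Xi$. It is locally bounded, because $\Xi$ is diagonal in class (E) and $|n_j-n_k|\le1$ in class (T). Part (a), applied along subsequences, gives
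\begin{equation}\label{SY}
N^{-2}\cS(\hat Y\hat Y^*)\longrightarrow\frac1{4\pi}\int_{\D_R}e(\Xi)=\frac1{4\pi}\int_{\D_R}|\nabla\theta|^2-\frac12\sum_jm_j^2\log R.
\end{equation}

\section{The rate function}\label{s3}

\subsection{Profiles and duality}

A \emph{profile} consists of a flag field $F$ and a locally Lipschitz map $\lambda:\C\to\R^r$ such that
\[
\lambda_1\ge\dots\ge\lambda_r,\qquad\lambda_p=\lambda_{p+1}\ \text{on }\Gamma_p,\qquad\lambda=\theta\ \text{near infinity}.
\]
We denote it simply by $\lambda$. Every flag field carries a profile: multiply $\theta$ by a cutoff function vanishing on a large disc. Set
\[
\cD(\lambda)=\frac1{4\pi}\int_\C\big(|\nabla\lambda|^2-|\nabla\theta|^2\big),\qquad\lambda_\ell(z)=\max\{\lambda_p(z):z\in\Omega_p\}.
\]
Off the arcs, $\lambda_\ell=\lambda_j$, where $j$ is the first index with $\ell|_{F_j}\ne0$. If this index takes two values $j<j'$ near a point, the point lies on $\Gamma_j,\dots,\Gamma_{j'-1}$, so that $\lambda_j=\lambda_{j'}$ there. Hence $\lambda_\ell$ is locally Lipschitz, and $|\nabla\lambda_\ell|\le|\nabla\lambda|$. Define
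\[
\cI_\lambda(\mu)=\frac12I(\mu)+\int(V-\lambda_\ell)\,d\mu-\cD(\lambda),\qquad
\Lambda(\mu)=\inf_\lambda\Big\{\cD(\lambda)+\int\lambda_\ell\,d\mu\Big\},
\]
with $\cI_\lambda(\mu)=+\infty$ if $\int Vd\mu=\infty$.

Let $\Pi$ be the Euclidean projection of $\R^r$ on the cone $\{v_1\ge\dots\ge v_r\}$. It is a contraction. It replaces $v$ by its mean on consecutive blocks of indices, and each final segment of a block has at least the mean of the block. Consequently
\begin{equation}\label{iso}
v_p\le v_{p+1}\ \Rightarrow\ (\Pi v)_p=(\Pi v)_{p+1},\qquad\quad(\Pi v)_p\le\max_{k\ge p}v_k.
\end{equation}

\begin{proposition}\label{dual}
The minimum defining $\cI_F(\mu)$ is attained, and it equals the supremum of $\cI_\lambda(\mu)$ over the profiles with flag field $F$. In particular, when $\int Vd\mu<\infty$,
\[
\cI(\mu)=\sup_\lambda\cI_\lambda(\mu)=\frac12I(\mu)+\int Vd\mu-\Lambda(\mu).
\]
\end{proposition}

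\begin{proof}
We may assume that $I(\mu)$ and $\int Vd\mu$ are finite. Let $\mathcal X$ be the set of maps $\theta+\varphi$, with $\varphi:\C\to\R^r$ Lipschitz and compactly supported. An admissible $\nu$ is given by the $\mu_p$ and by the positive measures $\kappa_p=\sigma_p+\mu_{p+1}+\dots+\mu_r-\nu_p$ on $\Gamma_p$. For $\lambda\in\mathcal X$ put
\[
L(\lambda)=\cD(\lambda)+\sum_{p\le r}\int\lambda_p\,d\mu_p+\sum_{p<r}\int(\lambda_p-\lambda_{p+1})\,d\kappa_p.
\]
Integration by parts gives
\[
L(\theta+\varphi)=L(\theta)+\frac1{4\pi}\int|\nabla\varphi|^2+\sum_{p\le r}\int\varphi_p\,d(\nu_{p-1}-\nu_p).
\]
By \eqref{norm}, $\cJ(\mu,\nu)=\frac12I(\mu)+\int Vd\mu-\inf_{\mathcal X}L$. A profile with flag field $F$ satisfies $L(\lambda)\le\cD(\lambda)+\int\lambda_\ell\,d\mu$. Therefore $\cJ(\mu,\nu)\ge\cI_\lambda(\mu)$.

For the converse, take $f_p\in C_c(\Gamma_p)$ and $g_p\in C_c(\Omega_p)$, and set
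\[
v(f,g)=\inf\Big\{\cD(\lambda)+\int\max_{p:\,x\in\Omega_p}(\lambda_p+g_p)\,d\mu\ :\ \lambda\in\mathcal X,\ \lambda_p-\lambda_{p+1}+f_p\le0\text{ on }\Gamma_p\Big\}.
\]
This function is convex, non-decreasing and never $+\infty$. Replacing $\lambda$ by $\Pi\lambda$ and using \eqref{iso}, we see that $v(0,0)$ is the infimum of $\cD(\lambda)+\int\lambda_\ell\,d\mu$ over the profiles with flag field $F$. If it is $-\infty$, there is nothing more to prove.

Otherwise $v$ is finite everywhere, and the Hahn--Banach theorem provides a linear form below $v-v(0,0)$. This form is positive since $v$ is non-decreasing. So there are positive Radon measures $\kappa_p$ on $\Gamma_p$ and $\mu_p$ on $\Omega_p$ with
\[
v(f,g)\ge v(0,0)+\sum\int f_p\,d\kappa_p+\sum\int g_p\,d\mu_p.
\]
Taking $f=0$ and all $g_p$ equal to one function shows that $\sum\mu_p=\mu$. Given $\lambda\in\mathcal X$, take $f_p=\lambda_{p+1}-\lambda_p$ and $g_p=-\chi\lambda_p$, where the cutoff $\chi$ increases to $1$. Then $v(f,g)\le\cD(\lambda)+o(1)$, and we obtain $L(\lambda)\ge v(0,0)$. The corresponding $\nu$ realizes the claimed value.
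\end{proof}

\subsection{Two constructions of profiles}

The first lemma turns an irregular limiting object into a profile. We put $K_r=\C$ and $F_r=E$ in its statement.

\begin{lemma}\label{round}
Let $R$ be large and $0<\eta<1$. Let $\lambda_1\ge\dots\ge\lambda_r$ be locally Lipschitz, with $\lambda=\theta$ for $|z|\ge R$, and let $K_p=\{\lambda_p-\lambda_{p+1}\ge\eta\}$. Suppose that we are given subspaces $F_p(z)$ of dimension $p$ for $z\in K_p$, which are locally constant on $K_p$, nested where they are defined, and equal to $F_p^\infty$ for $|z|\ge R$. Then there is a profile $\tilde\lambda$ such that $\tilde\lambda_1\le\lambda_1$, $|\nabla\tilde\lambda|\le|\nabla\lambda|$ in $\D_R$, and
\[
\cD(\tilde\lambda)\le\cD(\lambda)+C_R\,\eta,\qquad
\tilde\lambda_\ell(z)\le2r\eta+\max\{\lambda_p(z):z\in K_p,\ \ell|_{F_p(z)}\ne0\}.
\]
\end{lemma}

\begin{proof}
Cut $\overline\D_R$ by a square grid into closed cells on which each $\lambda_p-\lambda_{p+1}$ oscillates by less than $\eta$. On a cell, keep the subspaces $F_p$ for which $K_p$ contains the cell, and complete them to a constant flag. Use $F^\infty$ outside the disc. For this flag field, the points of $\Gamma_p$ satisfy $\lambda_p-\lambda_{p+1}<2\eta$ in $\overline\D_R$ and $\lambda_p=\lambda_{p+1}$ outside.

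Let $0\le\chi\le1$ be a Lipschitz cutoff equal to $1$ on $\D_R$ and to $0$ outside $\D_{R+1}$. Put
\[
\tilde\lambda=\Pi\big(\lambda-2\eta\chi\cdot(r-1,\dots,1,0)\big).
\]
By \eqref{iso} this is a profile and $\tilde\lambda_p\le\lambda_p$. The bounds on the gradient and on $\cD$ hold because $\Pi$ is a contraction. Finally let $z\in\Omega_p$. Let $k\ge p$ be the first index with $\lambda_k(z)-\lambda_{k+1}(z)\ge2\eta$, or $k=r$ if there is none. Then $\ell|_{F_k(z)}\ne0$ and $\lambda_p(z)\le\lambda_k(z)+2r\eta$.
\end{proof}

\begin{lemma}\label{mid}
For any profiles $\lambda,\lambda'$ and any $\eps>0$, there is a profile $\tilde\lambda$ with $\cI_{\tilde\lambda}\ge\frac12(\cI_\lambda+\cI_{\lambda'})-\eps$.
\end{lemma}

\begin{proof}
Consider a region where both flag fields are constant. There are a basis $(v_j)$ and a permutation $\pi$ such that $F_p=\operatorname{span}\{v_j:j\le p\}$ and $F_p'=\operatorname{span}\{v_j:\pi(j)\le p\}$. Put $t_j=\frac12(\lambda_j+\lambda'_{\pi(j)})$.

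At a point $z$ on the boundary of several regions, the filtration $E_s=\operatorname{span}\{v_j:\lambda_j(z)\ge s\}$ does not depend on the region, since $\lambda_p=\lambda_{p+1}$ on $\Gamma_p$. The same holds for the filtration $E_s'$ of $\lambda'$, and hence for
\[
\operatorname{span}\{v_j:t_j(z)\ge t\}=\sum_{s+s'=2t}E_s\cap E'_{s'}.
\]
So the decreasing rearrangement $\lambda''$ of $(t_j)$ is well defined and locally Lipschitz on $\C$. The span $F_p''$ of the $v_j$ with the $p$ largest $t_j$ is locally constant on $\{\lambda''_p>\lambda''_{p+1}\}$. Moreover $|\nabla\lambda''|^2\le\frac12(|\nabla\lambda|^2+|\nabla\lambda'|^2)$.

If $\ell|_{F_p''}\ne0$, then $\ell(v_j)\ne0$ for some $j$ with $t_j\ge\lambda_p''$. This gives $\lambda_p''\le\frac12(\lambda_\ell+\lambda_\ell')$. It remains to apply Lemma \ref{round} with a small $\eta$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} (a) and Theorem \ref{maxmin}}

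We use here that $\cI\not\equiv+\infty$, which is shown in Section \ref{ub}.

Each $\cI_\lambda$ is a weighted logarithmic energy with a continuous confining field, so it has compact level sets \cite[Lemma 2.6.2]{AGZ}. By Proposition \ref{dual} the same holds for $\cI_F$ and $\cI$. The same proposition shows that $\cI_F-\frac12I$ and $\cI-\frac12I$ are convex. This proves Theorem \ref{main} (a) and the existence and uniqueness of $\mu_F$. It also gives
\[
\cI(\mu^*)\ge\cI_F(\mu^*)\ge\mathcal E(F)+\tfrac12\|\mu^*-\mu_F\|^2.
\]

It remains to show that $\sup_F\mathcal E(F)\ge t$ for every $t<\cI(\mu^*)$. By compactness, there are finitely many profiles $\lambda^i$ with $\max_i\cI_{\lambda^i}>t$ everywhere. These functions are convex. By the separation theorem, some convex combination satisfies $\sum c_i\cI_{\lambda^i}\ge t$. Their differences are bounded on their common domain, so we may take the $c_i$ dyadic at the cost of an error $\eps$. Repeated use of Lemma \ref{mid} then gives a profile with $\cI_\lambda\ge t-2\eps$. Its flag field satisfies $\mathcal E(F)\ge t-2\eps$. \qed

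\section{Proof of Theorem \ref{main} (b), (c), (d)}\label{s4}

\subsection{The upper bound}\label{ub}

\begin{proposition}\label{upper}
For every profile $\lambda$ and every compact $K\subset\C$, uniformly for $x\in K^N$,
\[
\log|D_N(x)|\le N^2\cD(\lambda)+N\sum_i\lambda_\ell(x_i)+o(N^2).
\]
\end{proposition}

\begin{proof}
Choose a large $R$ such that $K\subset\D_{R-2}$ and $(\lambda,F)=(\theta,F^\infty)$ outside $\D_{R-2}$. We build a test function for Corollary \ref{test}.

Let $f$ be one of the finitely many flags that $F$ takes in $\D_{R+1}$. By the Bruhat decomposition, $f_p=\operatorname{span}(v_1,\dots,v_p)$, where the $v_p$ are the columns, in some order, of a lower triangular matrix with unit diagonal. Put
\[
H_f=\sum_pe^{2N\lambda_p}v_pv_p^*.
\]
For this map $\alpha$ is diagonal, and the bracket in \eqref{S} equals $N^2|\nabla\lambda|^2$. Where $F=f$ we have $\varphi_1=N\lambda_\ell$.

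Up to constant factors, $H_f$ is comparable to the sum of $e^{2N\lambda_p}$ times the projection on $f_p$. In this sum one may drop the indices with $\lambda_p-\lambda_{p+1}=O(1/N)$. Hence $H_f(z)$ and $H_{f'}(z)$ are comparable whenever both values $f,f'$ occur within distance $1/N$ of $z$.

Let $\chi_f$ be the indicator function of $\{F=f\}$, mollified at scale $1/N$, and let $H=\sum_f\chi_fH_f$. Then $\varphi_1=N\lambda_\ell+O(1)$, and $H$ is $O(N)$-Lipschitz for the invariant metric $\|H^{-1/2}dH\,H^{-1/2}\|$. In particular $X=O(N)$. Outside a set whose area tends to zero, $H$ is locally one of the $H_f$. Therefore
\[
\cS(H)=\frac{N^2}{4\pi}\int_{\D_R}|\nabla\lambda|^2+o(N^2).
\]

By Lemma \ref{weights} (c), $H$ and $\hat Y\hat Y^*$ are at distance $O(\delta N)+o(N)$ in the collar $R-\delta\le|z|\le R$. In this collar we interpolate between them along geodesics. The invariant metric has non-positive curvature, so the new map is still $O(N)$-Lipschitz, with a constant independent of $\delta$. It has the required boundary values, and $\cS$ has changed by $O(\delta N^2)$.

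Apply Corollary \ref{test} with $\eps=1/N$. Use \eqref{SY} and the bound $P\ge R^{\sum n_j^2}|D_N|^2$ from \eqref{CB}, and let $\delta\to0$.
\end{proof}

Lemma \ref{weights} (b) and (d) show that a point $x_i$ can be replaced by a suitable point of $[0,1]$, at the price of dividing $|D_N|$ by at most $e^{CN(1+|x_i|^d)}$. We do this for all points with $|x_i|>L+1$. Proposition \ref{upper} then gives, on all of $\R^N$,
\[
\log|D_N(x)|\le N^2\cD(\lambda)+N\sum_ig_L(x_i)+o(N^2).
\]
Here $g_L$ is continuous, equals $\lambda_\ell$ on $[-L,L]$, and satisfies $|g_L|\le C_\lambda(1+|x|^d)$ with $C_\lambda$ independent of $L$.

Thus, up to the factor $e^{N^2\cD(\lambda)+o(N^2)}$, the measure $Z_N\PP_N$ is dominated by the log-gas $|\Delta(x)|\prod e^{-N(V-g_L)(x_i)}dx_i$. This gas is exponentially tight and satisfies the large deviation upper bound with the functional $\frac12I(\mu)+\int(V-g_L)d\mu$ \cite[Section 2.6.1]{AGZ}. Apply that bound to balls shrinking to a given $\mu$, let $L\to\infty$, and optimize over $\lambda$. With exponential tightness and Proposition \ref{dual}, we obtain for every closed set $\mathcal F$
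\begin{equation}\label{UB}
\limsup N^{-2}\log\big(Z_N\PP_N(\mu^N\in\mathcal F)\big)\le-\inf_{\mathcal F}\cI.
\end{equation}

Next, enlarge a minor by one column of $S_0$ and one point. As a function of the new point, the new minor is of the form in Lemma \ref{weights} (d), and one of its coefficients is the old minor up to sign. By induction, $\E\log|D_N|\ge-CN^2$ for independent uniform points of $[0,1]$. Jensen's inequality gives $Z_N\ge e^{-CN^2}$, so \eqref{UB} shows that $\cI\not\equiv+\infty$.

\subsection{A lower bound for the Pick determinant}

Fix $C_0$ such that $|\theta|$ and $N^{-1}\log\|Y_N\|$ are at most $(C_0-1)(1+|z|^d)$. Let $\Lambda_R$ be defined like $\Lambda$, using only the profiles that satisfy
\begin{equation}\label{apriori}
\lambda_1(z)\le C_0(1+|z|^d)+\log R.
\end{equation}

\begin{proposition}\label{pick}
Let $R$ be large and $\delta>0$. Let $\mu$ be a positive measure on $[-R/2,R/2]$ with finite energy and mass at most $1$. There are finitely supported measures $\mu_0$ on $\R$, obtained by moving the mass of $\mu$ by arbitrarily small distances, with the following property. If $y$ lists each atom $a$ of $\mu_0$ exactly $\lfloor N\mu_0(\{a\})\rfloor$ times, then
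\[
\liminf_{N\to\infty}\frac1{2N^2}\log\frac{P}{|\Delta|^2}(y)\ge\Lambda_R(\mu)+\frac12I(\mu)+\frac12\sum_jm_j^2\log R-\delta.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1 (Discretization).}
Let $\tilde\mu$ be the convolution of $\mu$ with the uniform distribution on a short interval. It has a bounded density, and $\|\mu-\tilde\mu\|$ is as small as we wish. For a large integer $k$, let $\mu_0$ give the mass $\tilde\mu([a,a+1/k))$ to each $a\in\mathbb Z/k$. There are $O(k)$ atoms, each of mass $O(1/k)$. In this proof, $C$ may depend on $R$ and $\mu$, but not on $\tilde\mu$ or $k$.

Given radii $\rho_a\in[k^{-4},k^{-3}]$, let $\mu'$ be obtained by spreading each atom uniformly on the circle $|z-a|=\rho_a$. The potential of $\tilde\mu$ is continuous, and comparing sums with integrals gives $\|\mu'-\tilde\mu\|\to0$ as $k\to\infty$, uniformly in the radii.

Let $O$ be $\D_R$ with the small closed discs removed, and let $g=\int\log|b_x|\,d\mu'(x)$. On $O$ we have $g=\int\log|b_x|\,d\mu_0(x)$. Moreover
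\begin{equation}\label{green}
I_R:=-\int g\,d\mu'=\frac1{2\pi}\int_{\D_R}|\nabla g|^2=I(\mu')+\iint\log\Big|R-\frac{xx'}R\Big|\,d\mu_0(x)d\mu_0(x')\le C.
\end{equation}
In the small discs $|\nabla g|\le Ck$, so they contribute $O(k^{-3})$ to the Dirichlet integral.

Apply Proposition \ref{exact} to $\hat Y$ and $y$, and put $T_N=N^{-2}\big(\cS(\Phi\Phi^*)+\sum h(y_i)\big)$. By \eqref{cauchy}, \eqref{SY} and \eqref{green}, it suffices to prove, for a suitable choice of radii,
\begin{equation}\label{goal}
\liminf T_N\ge\Lambda_R(\mu)+\frac1{4\pi}\int_{\D_R}|\nabla\theta|^2+\frac12I_R-\frac\delta2.
\end{equation}
We pass to a subsequence realizing the liminf. The right-hand side is at most $C$, and $|h|\le CN$. We may therefore assume that $\cS(\Phi\Phi^*)\le CN^2$.

\medskip\noindent
\textbf{Step 2 (Passing to the limit).}
Let $\Psi=\hat Y\Theta=[B]\Phi$. The second expression shows that $\Psi^{-1}\Psi'$ is holomorphic except for simple poles at the atoms. The first shows that it is $O(N)$ on $|z|=R$, where $\Theta$ is unitary. Apply the maximum principle to $\prod_a(z-a)\,\Psi^{-1}\Psi'$. For fixed $k$, it follows that $N^{-1}\Psi^{-1}\Psi'$ is bounded on compact subsets of $\overline\D_R$ minus the atoms.

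Along a further subsequence, Lemma \ref{wkb} provides a map $\lambda$ and locally constant subspaces $F_p$ on $\{\lambda_p>\lambda_{p+1}\}$. The derivative bounds in its proof hold up to the circle $|z|=R$. There $\lambda=\theta$ and $F_p=F_p^\infty$, by Lemma \ref{weights} (c). We may also assume that $N^{-1}\log|\ell\Psi|$ converges to a function $u$, locally uniformly off the atoms. The singular value decomposition gives
\begin{equation}\label{u}
u(z)\ge\lambda_p(z)\qquad\text{whenever $F_p(z)$ is defined and }\ell|_{F_p(z)}\ne0.
\end{equation}

The functions $\varphi_j$ of $\Psi\Psi^*$ are those of $\Phi\Phi^*$, except that $\log|B|$ is added to $\varphi_1$. On $O$, $N^{-1}\log|B|$ converges smoothly to $g$. Let $\psi_N=N^{-1}\log|\ell\Phi|$; its Dirichlet integral is at most $C$. Both parts of Lemma \ref{wkb} now give
\begin{equation}\label{en}
\frac1{4\pi}\int_O|\nabla\lambda|^2\le\liminf\Big(\frac{\cS(\Phi\Phi^*)}{N^2}+\frac1{2\pi}\int_O\nabla\psi_N\cdot\nabla g\Big)+\frac12I_R\le C.
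\end{equation}
In the middle integral we may replace $O$ by $\D_R$, with an error $o_k(1)$ that tends to zero as $k\to\infty$. By Green's formula that term becomes $\int(h/N-\psi_N)\,d\mu'$. On the small circles $\psi_N\to u-g$, and $\int h\,d\mu'=\int h\,d\mu_0$. Therefore, for all choices of radii,
\begin{equation}\label{en2}
\frac1{4\pi}\int_O|\nabla\lambda|^2+\int u\,d\mu'+\frac12I_R\le\lim T_N+o_k(1).
\end{equation}

\medskip\noindent
\textbf{Step 3 (Filling the holes).}
By \eqref{en} with all radii equal to $k^{-4}$, the Dirichlet integral of $\lambda$ over the annuli $k^{-4}<|z-a|<k^{-3}$ is at most $C$. So we can choose the radii such that
\[
\tau_a=\int_0^{2\pi}\big|\partial_t\lambda(a+\rho_ae^{it})\big|^2dt\qquad\text{satisfy}\qquad\sum_a\tau_a\le\frac C{\log k}.
\]
In each small disc, redefine $\lambda$ by linear interpolation along radii, between its boundary values and their mean at the center. This costs a Dirichlet integral of at most $C\tau_a$. On each closed disc, every $\lambda_p-\lambda_{p+1}$ now oscillates by less than $\eta=C(\log k)^{-1/2}$.

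If a disc meets $\{\lambda_p-\lambda_{p+1}\ge\eta\}$, then $\lambda_p>\lambda_{p+1}$ on its whole boundary. So $F_p$ is constant on that boundary, and we extend it to the disc. Outside $\D_R$ we use $\theta$ and $F^\infty$. Lemma \ref{round} yields a profile $\tilde\lambda$. It satisfies \eqref{apriori} because $\|\Psi\|\le R^N\|Y_N\|$.

By \eqref{u}, $\tilde\lambda_\ell\le u+2r\eta$ on the small circles. The Dirichlet integral of $\tilde\lambda_\ell$ in $\D_R$ is at most $C$. Extending this function by reflection in the circle, we get $\int\tilde\lambda_\ell\,d(\mu-\mu')\le C\|\mu-\mu'\|$. Hence
\[
\Lambda_R(\mu)+\frac1{4\pi}\int_{\D_R}|\nabla\theta|^2\le\frac1{4\pi}\int_O|\nabla\lambda|^2+\int u\,d\mu'+C\|\mu-\tilde\mu\|+o_k(1).
\]
Together with \eqref{en2}, this proves \eqref{goal} when $\tilde\mu$ is close to $\mu$ and $k$ is large.
\end{proof}

\subsection{The lower bound}\label{lb}

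Fix $\mu$ with $\cI(\mu)<\infty$. Then $I(\mu)$, $\int|x|^qd\mu$ and $\Lambda(\mu)$ are finite. In this section, the distance between probability measures on $\C$ is the Wasserstein distance of order $q$. We first extract $D_N$ from the Pick determinant.

\begin{proposition}\label{point}
For every $0<\eps<1$ there is a compact $K\subset\C$ with the following property. For all large $N$, there is $x\in K^N$ whose empirical measure is within $\eps$ of $\mu$, such that $|\im x_i|\le\eps$ for all $i$ and
\[
\log|D_N(x)|\ge N^2(\Lambda(\mu)-\eps).
\]
\end{proposition}

\begin{proof}
Let $R$ be large, $L=(\log R)^2$, and let $\mu_L$ be the restriction of $\mu$ to $[-L,L]$. In this proof $C$ does not depend on $R$, and $o_R(1)\to0$ as $R\to\infty$. Since $\mu(|x|>L)\log R\to0$, \eqref{apriori} gives $\Lambda_R(\mu_L)\ge\Lambda(\mu)-o_R(1)$.

Apply Proposition \ref{pick} to $\mu_L$ with $\delta=1/R$, and let $n\le N$ be the length of $y$. Add to the $y_i$ independent random variables, uniform on the disc of radius $\eps/2$. By \eqref{CB}, $\log(P/|\Delta|^2)$ is plurisubharmonic, so its mean is at least its value at $y$. Convolution decreases the logarithmic energy. Hence the mean of $\log|\Delta|^2$ is at least $-N^2(I(\mu_L)+1/R)$, provided that $\mu_0$ is close enough to $\mu_L$ and $N$ is large. So some $x\in\C^n$ with $|x_i-y_i|\le\eps/2$ satisfies
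\[
\sum_SR^{-2t(S)}|D_S(x)|^2\ge e^{2N^2(\Lambda(\mu)-o_R(1))}.
\]
The sum of $e^{-t(S)}$ over all finite sets $S$ is bounded by a constant depending only on $r$. Thus there is a set $S$ with
\begin{equation}\label{minor}
|D_S(x)|\ge(R/2)^{t(S)}\,e^{N^2(\Lambda(\mu)-o_R(1))}.
\end{equation}

The entries of $D_S$ obey
\begin{equation}\label{entry}
|x_i^lw_j(x_i)|\le e^{CN(1+|x_i|^d)}(L+2)^{(l-n_j)_+}.
\end{equation}
Hence $|D_S(x)|\le e^{CN^2}(L+2)^{t(S)}$, and comparison with \eqref{minor} gives $t(S)\le CN^2/\log R$. A symmetric difference of size $s$ forces $t(S)\ge s^2/(4r)$. So $S$ and $S_0$ differ by $o_R(1)N$ elements. Also $t(S)\log(L+2)=o_R(1)N^2$.

Expand $D_S$ along the columns in $S\setminus S_0$. By uniform integrability, the sum of $1+|x_i|^d$ over any $o_R(1)N$ indices is $o_R(1)N$. By \eqref{minor} and \eqref{entry}, some minor with columns $S\cap S_0$ has modulus at least $e^{N^2(\Lambda(\mu)-o_R(1))}$.

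Now add the columns of $S_0\setminus S$ one at a time, each with a new point of $[0,1]$. By Lemma \ref{weights} (d), the point can be chosen so that the modulus is divided by at most $e^{CN}$. In total we have removed and added $o_R(1)N$ points, and lost a factor $e^{o_R(1)N^2}$. For large $R$, the resulting configuration has the required properties.
\end{proof}

It remains to pass from one complex configuration to a set of real configurations of sufficient volume. Consider the entire function $\widetilde D_N=D_N/\Delta$, and put $T=\Lambda(\mu)+\frac12I(\mu)$. Let $\mathcal O\ni\mu$ be open and let $\delta>0$.

We claim that $\mu$ has a neighborhood $\mathcal U$ such that
\begin{equation}\label{two}
N^{-2}\log|\Delta(x)|\le-\tfrac12I(\mu)+\delta,\qquad N^{-2}\log|\widetilde D_N(x)|\le T+\delta,
\end{equation}
for large $N$ and all configurations in any fixed compact set whose empirical measure lies in $\mathcal U$. The first bound follows by truncating the logarithm from below. For the second, choose a profile that nearly realizes $\Lambda(\mu)$. Bound $\log|\widetilde D_N(x)|$ by its mean when the $x_i$ are moved independently and uniformly in discs of a small fixed radius $\tau$. By Proposition \ref{upper}, this mean is at most
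\[
N^2\Big(\cD(\lambda)+\int\lambda_\ell\,d(\mu^N*\chi_\tau)+\frac12I(\mu^N*\chi_\tau)+o(1)\Big),
\]
where $\chi_\tau$ is the uniform distribution on $\D_\tau$. The bracket is continuous in $\mu^N$, and $I(\mu*\chi_\tau)\le I(\mu)$. The claim follows.

Shrink $\mathcal U$ so that its measures on $\R$ lie in $\mathcal O$ and integrate $V$ to within $\delta$ of $\int Vd\mu$. Choose $\eta>0$ such that $\mathcal U$ contains the closed ball of radius $6\eta$ around $\mu$. Take $x$ from Proposition \ref{point}, with $\eps\le\min(\eta,\delta)$. For $\xi\in[0,1]^N$ and complex $s,t$ with $|s|,|t|<2$, put
\[
z=\re x+s\im x+t\eta\xi,\qquad u(s,t)=N^{-2}\log|\widetilde D_N(z)|-T-\delta.
\]
The function $u$ is plurisubharmonic. By \eqref{two}, $u\le0$ and $u(i,0)\ge-3\delta$. Apply \eqref{harnack} first in $s$ and then in $t$. This shows that the mean of $u$ over $[\frac12,1]^2$ is at least $-C\delta$, with an absolute constant $C$.

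Let $\xi$ be uniformly distributed. By Fubini's theorem, there are $s,t\in[\frac12,1]$ with $\E u(s,t)\ge-C\delta$. For these values, $z$ is uniformly distributed on a real cube of side at least $\eta/2$. The kernel $a\mapsto\E\log|a+t\eta(\xi_1-\xi_2)|$ is uniformly continuous on $\R$, uniformly in $t$. Since convolution decreases the energy, we get $\E\log\Delta(z)^2\ge-N^2(I(\mu)+\delta)$ if $\eps$ is small enough and $N$ is large. Jensen's inequality on the cube gives
\[
Z_N\PP_N(\mu^N\in\mathcal O)\ge(\eta/2)^N\exp\Big\{N^2\Big(T-I(\mu)-\int Vd\mu-C\delta\Big)\Big\}.
\]
Let $\delta\to0$ and use Proposition \ref{dual}. We obtain
\begin{equation}\label{LB}
\liminf N^{-2}\log\big(Z_N\PP_N(\mu^N\in\mathcal O)\big)\ge-\inf_{\mathcal O}\cI.
\end{equation}

Taking $\mathcal F=\mathcal O=\cM_1(\R)$ in \eqref{UB} and \eqref{LB} gives Theorem \ref{main} (b). Parts (c) and (d) follow on dividing by $Z_N$. \qed

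\subsection{Proof of Corollary \ref{wishart}}

Let $b$ be the list of squared singular values of $A$. By \cite[Section 2.1]{HK}, the eigenvalues of $X^*X$ have a density proportional to $\Delta(x)^2J_\alpha(x)\prod x_i^\alpha e^{-Nx_i}$, where
\[
J_\alpha(x)=\frac{\det[\phi_\alpha(N^2x_ib_j)]}{\Delta(x)\Delta(b)},\qquad\phi_\alpha(t)=\sum_{l\ge0}\frac{t^l}{l!\,\Gamma(l+\alpha+1)},
\]
extended by continuity. The Cauchy--Binet formula expands $J_\alpha$ in products of Schur polynomials with positive coefficients. For $\alpha,\alpha'>-1$ and $\eps>0$, we have $\Gamma(l+\alpha+1)\le C_\eps(1+\eps)^l\,\Gamma(l+\alpha'+1)$. It follows that
\begin{equation}\label{alpha}
J_{\alpha'}(x)\le C_\eps^N(1+\eps)^{N^2}J_\alpha((1+\eps)x).
\end{equation}

The functions $\phi_{-1/2}(t)$ and $\phi_{1/2}(t)$ are multiples of $\cosh2\sqrt t$ and $t^{-1/2}\sinh2\sqrt t$. Hence $J_{-1/2}J_{1/2}$ is a constant multiple of $\widetilde D_{2N}$, for the polynomials $\pm a_jz$, evaluated at the $2N$ points $\pm\sqrt{x_i}$. Up to a constant, $\widetilde D_{2N}$ is a Harish-Chandra--Itzykson--Zuber integral. So on real configurations, $g_N=(2N)^{-2}\log|\widetilde D_{2N}|$ is a Lipschitz function of the empirical measure for the Wasserstein distance of order $1$, with constant $\max a_j$.

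Section \ref{lb} now shows that $g_N\to\Lambda+\frac12I$ at every measure with finite energy and finite second moment. (If $\Lambda$ were $-\infty$ at such a measure, the proof of \eqref{two} would give $g_N\to-\infty$ there, against the Lipschitz bound.) The Lipschitz bound makes $g_N$ converge uniformly on compact sets for this distance. By \eqref{alpha}, $N^{-2}\log J_\alpha$ equals $2g_N$ plus a constant, with an error $o(1)(1+\int\sqrt x\,d\mu^N)$.

The centered Wishart matrix satisfies an LDP with rate function $I(\mu)+\int x\,d\mu$, up to a constant \cite[Section 5.5]{HP}. The limiting perturbation is weakly continuous on each set $\{\int x\,d\mu\le M\}$ and grows at most like $(\int x\,d\mu)^{1/2}$. Varadhan's lemma therefore applies, and gives the rate function
\[
I(\mu)+\int x\,d\mu-2\Lambda(\hat\mu)-I(\hat\mu)
\]
up to a constant. Since $I(\mu)=2I(\hat\mu)$, this equals $2\cI(\hat\mu)$. \qed

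\begin{thebibliography}{99}
\small
\bibitem{AGZ} G. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge Univ. Press, 2010.
\bibitem{ALT} A. I. Aptekarev, V. G. Lysov and D. N. Tulyakov, Random matrices with external source and the asymptotic behaviour of multiple orthogonal polynomials, \emph{Sb. Math.} 202 (2011).
\bibitem{BAG} G. Ben Arous and A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy, \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem{BB} R. Berman and S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, \emph{Invent. Math.} 181 (2010).
\bibitem{Bh} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{BDK} P. Bleher, S. Delvaux and A. B. J. Kuijlaars, Random matrix model with external source and a constrained vector equilibrium problem, \emph{Comm. Pure Appl. Math.} 64 (2011).
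\bibitem{BK} P. Bleher and A. B. J. Kuijlaars, Random matrices with external source and multiple orthogonal polynomials, \emph{Int. Math. Res. Not.} (2004).
\bibitem{BLW} T. Bloom, N. Levenberg and F. Wielonsky, Vector energy and large deviation, arXiv:1301.1095.
\bibitem{CDG} T. Cabanal-Duvillard and A. Guionnet, Large deviations upper bounds for the laws of matrix-valued processes and non-commutative entropies, \emph{Ann. Probab.} 29 (2001).
\bibitem{Do} S. K. Donaldson, Boundary value problems for Yang--Mills fields, \emph{J. Geom. Phys.} 8 (1992).
\bibitem{DK} M. Duits and A. B. J. Kuijlaars, Universality in the two-matrix model: a Riemann--Hilbert steepest-descent analysis, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{DKM} M. Duits, A. B. J. Kuijlaars and M. Y. Mo, The Hermitian two matrix model with an even quartic potential, \emph{Mem. Amer. Math. Soc.} 217 (2012).
\bibitem{ESS} P. Eichelsbacher, J. Sommerauer and M. Stolz, Large deviations for disordered bosons and multiple orthogonal polynomial ensembles, arXiv:1102.0792.
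\bibitem{GK} K. Gaw\c{e}dzki and A. Kupiainen, Coset construction from functional integrals, \emph{Nuclear Phys. B} 320 (1989).
\bibitem{GR} A. A. Gonchar and E. A. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, \emph{Math. USSR Sb.} 62 (1989).
\bibitem{Gu} A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, \emph{Comm. Math. Phys.} 244 (2004).
\bibitem{GH} A. Guionnet and J. Huang, Asymptotics of rectangular spherical integrals, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, \emph{J. Funct. Anal.} 188 (2002); addendum, 216 (2004).
\bibitem{HK} A. Hardy and A. B. J. Kuijlaars, Large deviations for a non-centered Wishart matrix, arXiv:1204.6261.
\bibitem{HP} F. Hiai and D. Petz, \emph{The Semicircle Law, Free Random Variables and Entropy}, Amer. Math. Soc., 2000.
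\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, arXiv:1311.7101.
\bibitem{Ku} A. B. J. Kuijlaars, Multiple orthogonal polynomial ensembles, arXiv:0902.1058.
\bibitem{KM} A. B. J. Kuijlaars and K. T.-R. McLaughlin, A Riemann--Hilbert problem for biorthogonal polynomials, \emph{J. Comput. Appl. Math.} 178 (2005).
\bibitem{KS} A. B. J. Kuijlaars and G. L. F. Silva, S-curves in polynomial external fields, \emph{J. Approx. Theory} 191 (2015).
\bibitem{MFS} A. Mart\'inez-Finkelshtein and G. L. F. Silva, Spectral curves, variational problems and the Hermitian matrix model with external source, arXiv:1907.08108.
\bibitem{Nu} J. Nuttall, Asymptotics of diagonal Hermite--Pad\'e polynomials, \emph{J. Approx. Theory} 42 (1984).
\bibitem{PW} A. M. Polyakov and P. B. Wiegmann, Theory of nonabelian Goldstone bosons in two dimensions, \emph{Phys. Lett. B} 131 (1983).
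\bibitem{Ra} E. A. Rakhmanov, Orthogonal polynomials and $S$-curves, arXiv:1112.5713.
\end{thebibliography}

\end{document}
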